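\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}[section]

\newcommand\pd{\partial}
\newcommand\R{\mathbb R}
\newcommand\T{\mathbb T}
\newcommand\ep{\varepsilon}
\newcommand\vt{\vartheta}
\newcommand\cA{\mathcal A}
\newcommand\cK{\mathcal K}
\newcommand\cQ{\mathcal Q}
\newcommand\cW{\mathcal W}
\newcommand\bu{\mathbf u}
\newcommand\bv{\mathbf v}
\newcommand\bb{\mathbf b}
\newcommand\su{\mathsf u}
\newcommand\sq{\mathsf q}
\newcommand\sy{\mathsf y}
\newcommand\jb[1]{\langle #1\rangle}
\newcommand\ay[1]{\langle #1\rangle_y}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Travelling waves in pipe flow]
{On the existence of travelling waves in pipe flow at large Reynolds numbers}
\author{Claude}
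\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q30, 35C07, 76D05, 76E30}
\keywords{Navier--Stokes equations, Hagen--Poiseuille flow, travelling waves,
secondary flow, critical layer.}

\begin{abstract}
We prove that the Navier--Stokes equations in a circular pipe, with no-slip wall
and constant driving pressure gradient, have three-dimensional travelling waves
for every axial period and every sufficiently large Reynolds number. The waves
converge in $C^1$ to the Hagen--Poiseuille flow as the Reynolds number tends to
infinity. Hence this flow, although linearly stable, is not globally stable.
Each wave consists of a weak axisymmetric secondary flow and of thin streamwise
rolls which sustain each other in a critical layer. A solvability condition
selects the radius of the layer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The loss of stability of laminar flow in a pipe has been a central question in
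fluid mechanics since the experiments of Reynolds \cite{Re}. No linear
instability has ever been found, so the other regimes cannot be obtained by
bifurcation from the Hagen--Poiseuille flow at a finite Reynolds number. To
prove that this flow is unstable ``in the large'' is one of the problems
discussed by Yudovich \cite{Yu}.

The rigorous theory has so far concerned stability. At small Reynolds numbers
the laminar flow attracts all solutions, see Joseph and Carmi \cite{JC}. Chen,
Wei and Zhang \cite{CWZ} proved that it is linearly stable at large Reynolds
numbers, and Wang and Xie \cite{WX} proved its local uniqueness among steady
axisymmetric flows.

On the other hand, following Nagata's computations for plane Couette flow
\cite{Nag} and Waleffe's self-sustaining process \cite{Wa}, travelling waves in
a pipe were found numerically by Faisst and Eckhardt \cite{FE} and by Wedin and
Kerswell \cite{WK}. There are also formal theories for large Reynolds numbers:
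the nonlinear critical layers of Smith and Bodonyi \cite{SB}, vortex--wave
interaction \cite{HS,BHS}, and the states concentrated near the axis of
Ozcakir, Tanveer, Hall and Overman \cite{OTHO}. To our knowledge, the existence
of a non-laminar travelling wave in a pipe has not been proved.

This paper gives such a proof. It is loosely inspired by an idea of Liu, Wang and
Yang \cite{LWY}, who extended the Prandtl instability of G\'erard-Varet and
Dormy \cite{GD} to monotone three-dimensional layers. For a mode with a given
tangential wave vector, the normal velocity solves a planar problem for the
projected profile, and the remaining velocity is driven by it. The wave vector
can be turned until the projected profile degenerates, and then an arbitrarily
weak secondary flow destroys stability. We consider modes with wave
vectors almost perpendicular to the axis of the pipe. The secondary flow which
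makes these modes neutral is a long axisymmetric wave. In contrast with
\cite{LWY}, it is not given: the modes have to generate it themselves. No
theorem of \cite{LWY} is used. The action of a plane wave on streamwise rolls
was studied formally by Craik \cite{Cr}, and the loop is of the general kind
described in \cite{HS,Wa}.

To state the problem, let $(x_*,X_*)\in(\R/L\mathbb Z)\times\{|X_*|<1\}$, with
$X_*\in\R^2$, and consider
\begin{equation}\label{ns}
\begin{cases}
\pd_t\bu_*+\bu_*\cdot\nabla\bu_*+\nabla p_*-\nu\Delta\bu_*=4\nu e_1,\\
\dv\bu_*=0,\qquad \bu_*|_{|X_*|=1}=0 .
\end{cases}
\end{equation}
The right side is the constant driving pressure gradient, and $p_*$ is periodic.
The Hagen--Poiseuille flow is $\bu_P=(1-|X_*|^2)e_1$.

The long wave has a complex dispersion relation, and both of its parts must be
satisfied. The real part fixes the amplitude of the rolls, and an identity shows
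that it has the required sign. The imaginary part is the main obstacle, because
the pipe has no symmetry that makes it vanish. We compute it to first order in
the curvature of the layer. For a suitable roll mode, which is not the lowest
one, it changes sign as the radius of the layer varies.

Section 2 contains the theorem and two propositions which imply it. Approximate
solutions are constructed in Section 3 and corrected in Section 4. The Appendix
treats an ordinary differential equation. It contains the only numerical input,
the summation of two explicit power series with error bounds.

\section{Main results}

\begin{theorem}\label{thm}
Let $L>0$ and $\gamma>0$. There is $\nu_0>0$ such that, for every
$\nu\in(0,\nu_0)$, the problem \eqref{ns} has a smooth solution of the form
$(\bu_*,p_*)(x_*-ct,X_*)$ with $0<c<1$, which is neither independent of $x_*$
nor axisymmetric, and satisfies
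\[
\|\bu_*-\bu_P\|_{L^\infty}\le\nu^{\frac23-\gamma},\qquad
\|\nabla(\bu_*-\bu_P)\|_{L^\infty}\le\nu^{\frac13-\gamma}.
\]
\end{theorem}

\begin{remark}
The $L^2$ distance from this solution to $\bu_P$ is positive and constant in
time. Thus $\bu_P$ is not globally attracting, and its basin of attraction
contains no $C^1$ ball about $\bu_P$ of radius independent of $\nu$. We make no
claim about the size of $\nu_0$ or the stability of the waves.
\end{remark}

Fix an integer $j\ge1$ with $1/(6j+6)<\gamma$. For a large integer $M$ and
$\alpha>0$, put
\begin{equation}\label{par}
\ep=\frac1M,\quad\delta=\alpha\ep,\quad k=\frac{2\pi M^j}L,\quad
r_0=\frac\alpha k,\quad c=1-r_0^2,\quad\mu=\frac{\nu M^3k^3}{2\alpha^4}.
\end{equation}
Let $x=-k(x_*-ct)\in\T=\R/2\pi\mathbb Z$ and $X=MX_*/r_0$. With $\theta$ the
polar angle of $X$, set
\[
\ell=\ep|X|,\qquad y=M\theta,\qquad z=\frac{\ell^2-1}{2\ep},\qquad
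h=\ell^2=1+2\ep z .
\]
Then $dX=dy\,dz$ and $|dX|^2=h\,dy^2+dz^2/h$. The critical layer is at $z=0$ and
the wall is at $\ell=1/r_0$. Write
$\bu_*-ce_1=2\ep r_0^2(-z-u_1,\delta\bu_\perp)$. The travelling wave problem for
$\bu=(u_1,\bu_\perp)$ is the case $d=0$ of
\begin{equation}\label{sc}
z\pd_x\bu+(\bu\cdot\nabla z)e_1+\bu\cdot\nabla\bu+(\delta^2\pd_x,\nabla_X)p
-\mu(\delta^2\pd_x^2+\Delta_X)\bu=d\,\mathbf F .
\end{equation}
Here $\bu$ is always divergence free, zero on the wall, $2\pi$-periodic in $y$
and invariant under the reflection $\theta\mapsto-\theta$. Triples denote
contravariant components in the coordinates $(x,y,z)$. The real number $d$ is an
auxiliary unknown. The force and the functional which fixes the phase are
\[
\mathbf F=\big(0,0,-\ep\mu\delta^{-2}h\chi(z)\sin x\big),\qquad
\mathcal P(\bu)=\int\chi(z)\,u_3\sin x\,dx\,dy\,dz,
\]
where $\chi\in C_c^\infty(-1,1)$ is even and equals $1$ near $0$.

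A quantity is called \emph{negligible} if it is $O(\ep^N)$ for every $N$. The
change of variables alters Sobolev norms only by powers of $\ep$.

\begin{prop}\label{p1}
There are $0<\alpha_1<\alpha_2$ and $\mu_0>0$ such that the following holds,
uniformly for $(\alpha,\mu)$ in any compact subset of
$[\alpha_1,\alpha_2]\times(0,\mu_0]$. There are smooth $(\bu^a,d^a)$, continuous
in $(\alpha,\mu)$, which solve \eqref{sc} with an error negligible in every
Sobolev space, and
\[
d^a=\ep\,d_2(\alpha,\mu)+O(\ep^{3/2}),\qquad
d_2(\alpha_1,\mu)>0>d_2(\alpha_2,\mu),
\]
where $d_2$ is continuous.
\end{prop}

\begin{prop}\label{p2}
There is an absolute integer $s_0$ with the following property. For such a
compact set there is $C$ such that, for small $\ep$, every solution $(\bu,d)$ of
the linearization of \eqref{sc} at $\bu^a$, with an additional force
$\mathbf f$, satisfies
\[
\|\bu\|_{H^{s_0+2}}+|d|\le\ep^{-C}\big(\|\mathbf f\|_{H^{s_0}}+|\mathcal P(\bu)|\big).
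\]
\end{prop}

We denote by $(n,m,\eta)$ the frequencies of $(x,y,z)$, with
$\hat f=\int e^{-i\eta z}f\,dz$, and by $f_n$ the $n$-th mode in $x$. The
averages in $x$ and $y$ are $\bar f$ and $\ay f$. Also $f_{\ne}=f-\bar f$ and
$\jb\xi=(1+|\xi|^2)^{1/2}$.

\section{The self-sustained layer}

This section proves Proposition \ref{p1}. We first let $\ep\to0$, and then solve
the limit system for small $\mu$.

\subsection{The mechanism}

Write $\bu=\bb+\ep^{1/2}\bv$, where $\bb=(b_1,0,b_3)=\ay\bu$ and $\bv=(u,v,w)$.
Put $\mathbf B=ze_1+\bb$ and
\[
\ep\Omega=\rot\bb:=\pd_zb_1-\delta^2h^{-1}\pd_xb_3 .
\]
Let $\nabla_{\bv}$ and $\boldsymbol\Delta$ be the convective derivative and the
vector Laplacian of \eqref{sc} in the new coordinates. Then \eqref{sc} is
equivalent to
\begin{equation}\label{full}
\begin{gathered}
\nabla_{\mathbf B}\bv+\nabla_\bv\mathbf B
+\ep^{1/2}\big(\nabla_\bv\bv-\ay{\nabla_\bv\bv}\big)
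+(\delta^2p_x,p_y/h,hp_z)=\mu\boldsymbol\Delta\bv,\\
\mathbf B\cdot\nabla\Omega-\mu(h\Omega)_{zz}-\mu\delta^2\Omega_{xx}
+\rot\ay{\nabla_\bv\bv}=\mu d\chi\cos x,\\
\mu h\bar\Omega=\overline{\ay{uw}}+\ep^{-1}\overline{b_1b_3},
\end{gathered}
\end{equation}
with $u_x+v_y+w_z=0$. Note that
$\ep^{-1}\pd_z\overline{b_1b_3}=\overline{b_3\Omega}$.

If $\Omega$ is localized near $z=0$ and the wall is ignored, then
\begin{equation}\label{bs}
\begin{gathered}
\bb=\Big(\psi_z-\ep\int_z^\infty\bar\Omega,\ 0,\ -\psi_x\Big),\qquad
\psi_n=-\int\mathcal G_n(z,z')\Omega_n(z')\,dz'\quad(n\ne0),\\
\mathcal G_n=\ell_<I_1(\alpha|n|\ell_<)\;\ell_>K_1(\alpha|n|\ell_>).
\end{gathered}
\end{equation}
Here $\bar\psi=0$, $\ell_<\le\ell_>$ are the values of $\ell$ at $z$ and $z'$,
and $I_i,K_i$ are the modified Bessel functions. The symmetry of $\mathcal G_n$
gives $\int\overline{b_3\Omega}\,dz=0$. Moreover,
\begin{equation}\label{green}
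\begin{gathered}
\mathcal G_n=g_n+\ep\Big(g_n\kappa_n(z+z')-\tfrac12|z-z'|\Big)+O(\ep^2),\\
g_n=I_1K_1,\qquad
\kappa_n=\frac{\alpha|n|}2\Big(\frac{I_0}{I_1}-\frac{K_0}{K_1}\Big),
\end{gathered}
\end{equation}
with argument $\alpha|n|$. We use these classical facts. The number
$g_n=\int_0^\infty J_1(t)^2\,t\,(t^2+\alpha^2n^2)^{-1}dt$ is positive and strictly
decreasing in $|n|$. The sequences $ng_n$ and $\kappa_n$ are bounded. Finally,
\begin{equation}\label{kap}
\kappa_1\to1\quad(\alpha\to0),\qquad\kappa_1\to\tfrac12\quad(\alpha\to\infty).
\end{equation}

At $\ep=0$ we have $\bb=(0,0,a(x))$. With $\Delta=\pd_y^2+\pd_z^2$ and
$D=z\pd_x+a\pd_z-\mu\Delta$, the equations become
\[
D\bv+we_1+a_xue_3+(0,p_y,p_z)=0,\qquad
D\Omega+\pd_z\ay{(u^2)_x+(uw)_z}=\mu d\chi\cos x .
\]
We eliminate $v$ and $p$, which leaves a planar equation for $w$ coupled to $u$
by the secondary flow $a$. We also put $\tilde\Omega=\Omega-\frac12\pd_z^2\ay{u^2}$.
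This corresponds to averaging along level sets of the axial velocity, as is done
for passive scalars in \cite{Nak}. Since $D(u^2/2)=-uw-\mu(u_y^2+u_z^2)$ and
$[\pd_z,D]=\pd_x$, we obtain the \emph{limit system}
\begin{equation}\label{lim}
\begin{gathered}
Du=-w,\qquad D\Delta w=a_x(u_{zz}-u_{yy}),\\
D\tilde\Omega=\mu E_{zz}+\mu d\chi\cos x,\qquad E=\ay{u_y^2+u_z^2},\qquad
a_n=ing_n\int\tilde\Omega_n\,dz .
\end{gathered}
\end{equation}
The $x$-average of the third equation is always taken in the integrated form
$\mu\pd_z\overline{\tilde\Omega}=-\mu\bar E_z+\overline{a\tilde\Omega}$. We impose
$\Im a_1=0$. The limit system, unlike \eqref{full}, has the symmetry
\[
\mathcal S:\ (x,y,z)\mapsto(\pi-x,y+\pi,-z),\qquad
(u,v,w,a,\Omega,d)\mapsto(-u,v,-w,-a,\Omega,-d).
\]

We seek a solution of the form
\[
a=\mu A,\quad u=(U+\mu\su)\cos y,\quad\Delta w=\mu(Q+\sq)\cos y,\quad
\tilde\Omega_{\ne}=\mu\sy,
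\]
where $U,Q$ depend only on $z$ and $\su,\sq,\sy$ have zero $x$-average. Let
$'=\pd_z$, $E_0=\frac12(U'^2+U^2)$ and $\mathcal L=z\pd_x-\mu\Delta$. Here
$\Delta$ means $\pd_z^2$ on $\sy$, and $\pd_z^2-1$ on the other unknowns. Then
\eqref{lim} reads
\begin{equation}\label{red}
\begin{aligned}
\mathcal L\su&=-\Delta^{-1}\sq-AU'-\big\{\mu(A\su')_{\ne}\big\},\\
\mathcal L\sq&=A_x(U''+U)+\big\{\mu(A_x(\su''+\su)-A\sq')_{\ne}-\mu AQ'\big\},\\
-\Delta Q&=\overline{A_x(\su''+\su)-A\sq'},\qquad
\Delta U=\Delta^{-1}Q+\big\{\mu\overline{A\su'}\big\},\\
\mathcal L\sy&=AE_0'+d\chi\cos x
+\big\{E_{\ne}''+A(\bar E-E_0)'-\mu A\,\overline{A\sy}-\mu(A\sy')_{\ne}\big\},\\
A_n&=ing_n\hat\sy_n(0).
\end{aligned}
\end{equation}
The terms in braces will be errors.

Drop them, set $\mu=0$, and write $\su_1=iA_1\Theta$, $\sq_1=A_1q$. This gives
\begin{equation}\label{inv}
zq=U''+U,\quad\Delta W=q,\quad z\Theta=W+U',\qquad
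\hat q(+\infty)=\hat\Theta(+\infty)=0 .
\end{equation}
For real $U$ with $\jb\eta^{7/2}\hat U\in L^\infty$, define
\[
\cK U=-2\Delta^{-3}\Re(\Theta''+\Theta-q'),\qquad
\cQ(U)=-\int_0^\infty\eta\hat E_0\,d\eta .
\]
The operator $\cK$ is compact on this space, since $\widehat{\cK U}$ is
$O(\jb\eta^{-4})$ and locally Lipschitz. If only $A_{\pm1}$ is kept in the
equation for $Q$, we arrive at
\begin{equation}\label{zero}
U=A_1^2\,\cK U,\qquad
A_n=g_n\cQ(U)A_n+\tfrac{i\pi}2g_1d\,1_{n=1}\quad(n\ge1).
\end{equation}
The following lemma is proved in the Appendix.

\begin{lemma}\label{eig}
There is $\cA\in(14.52,14.56)$ such that $1/\cA$ is an algebraically simple
eigenvalue of $\cK$, with an even eigenfunction $U$ satisfying $\cQ(U)>0$. For
integers $m\ge2$, the number $m^2/\cA$ is not an eigenvalue.
\end{lemma}

Normalize this eigenfunction by $g_1\cQ(U)=1$. Together with $A_1=\cA^{1/2}$,
$A_n=0$ for $n\ge2$, and $d=0$, it solves \eqref{zero}. This solution is
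nondegenerate. Indeed, let a dot denote an element of the kernel. The first
equation forces $\dot A_1=0$ and $\dot U=c'U$. The equation with $n=1$ gives
$2c'A_1+\frac{i\pi}2g_1\dot d=0$, so that $c'=\dot d=0$. The others are diagonal,
with factors $1-g_n/g_1\ge1-g_2/g_1>0$.

\subsection{Solution of the limit system}

\begin{prop}\label{p3}
Let $\alpha$ lie in a compact subset of $(0,\infty)$. For small $\mu$, the system
\eqref{lim} has an $\mathcal S$-invariant solution with $d=0$, $a$ smooth and
$u,w,\Omega$ Schwartz. It is continuous in $(\alpha,\mu)$, and $(U,A)$ tends to
the above solution of \eqref{zero} as $\mu\to0$. The linearization of
\eqref{lim} at this solution, with $d$ among the unknowns, is uniquely solvable
in the Schwartz class for Schwartz data.
\end{prop}

\begin{proof}
(1) \emph{Norms.} Put $\beta=\mu^{1/3}\le1$, $\vt=\frac1{10}$,
$\rho=\beta^{-4\vt}$ and
\[
[\eta]=\min(\jb\eta,1/\beta),\qquad\mathsf w_n=|n|+\beta|\eta|,\qquad
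\mathsf m_n=|n|\jb{\beta\eta}^{-2}+|n|^{2/3}+|\beta\eta|^2 .
\]
Call $\eta$ \emph{incoming} for the mode $n\ne0$ if $n\eta>0$, and
\emph{outgoing} otherwise. Given $e_-<0<e_+$, let $e=e_-$ at incoming and
$e=e_+$ at outgoing frequencies, and put
\[
\|f\|=\sum_{n\ne0}\rho^{|n|-1}\sup_\eta\,\mathsf w_n^{N'}[\eta]^{-e}|\hat f_n(\eta)| .
\]
For functions of $z$ alone use $\sup\jb{\beta\eta}^{N'}[\eta]^{-e}|\hat f|$, and
let $\|A\|=\sum\rho^{|n|-1}|n|^N|A_n|$. Here $N$ is any fixed large integer, and
the exponents are
\[
\begin{array}{c|ccccc}
&\su&\sq&\sy&U&Q\\ \hline
e&(-1-2\vt,\vt)&(-2\vt,1+\vt)&(-\vt,1+2\vt)&-7/2&\vt\\
N'&N+1&N&N&N+1&N
\end{array}
\]

We claim that, uniformly in $n\ne0$ and $\beta$,
\begin{equation}\label{Linv}
|\hat g_n|\le\mathsf m_n\mathsf w_n^{-N'}[\eta]^{e-1}\quad\Longrightarrow\quad
|\widehat{\mathcal L^{-1}g_n}|\le C\mathsf w_n^{-N'}[\eta]^e .
\end{equation}
Take $n>0$. Since $z\pd_x$ becomes $-n\pd_\eta$,
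\[
|\widehat{\mathcal L^{-1}g_n}(\eta)|\le\frac1n\int_\eta^\infty
e^{-\mu(\xi^3-\eta^3)/3n}|\hat g_n(\xi)|\,d\xi .
\]
As $\xi^3-\eta^3\ge(\xi-\eta)^3/4$, half of the exponential absorbs
$(\mathsf w_n(\eta)/\mathsf w_n(\xi))^{N'}$. On $|\xi|\le1/\beta$, use
$\mathsf m_n\lesssim n$ and integrate $[\xi]^{e-1}$. On $|\xi|\ge1/\beta$ we have
$[\xi]^{e-1}=\beta[\xi]^e$, the function $[\xi]^{e}$ is nonincreasing on $\R$, and
\[
\frac\beta n\int_\eta^\infty\mathsf m_n(\xi)\,e^{-\mu(\xi^3-\eta^3)/6n}\,d\xi\le C .
\]
This proves \eqref{Linv}. We measure the right sides in \eqref{red} by the
hypothesis of \eqref{Linv} or, in the equations for $U$ and $Q$, after applying
$\Delta^{-1}$.

\smallskip
(2) \emph{Multilinear estimates.} The terms outside braces are bounded, and those
in braces are $O(\beta^\vt)$. In all terms the powers of $\mathsf w$ and the
derivative on $A$ are covered by $\mathsf m$, because
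\[
\mathsf w_{n+n'}^N\lesssim|n'|^N+\mathsf w_n^N,\qquad
|n'|\le|n+n'|+\mathsf w_n,\qquad
\mathsf w_n\jb{\beta\eta}^{-2}+\jb{\beta\eta}^2\lesssim\mathsf m_n .
\]
It remains to count powers of $[\eta]$ and $\rho$. Outside braces this is read
from the table. A product of two nonzero modes with nonzero output costs a factor
$\rho$ if their signs agree, and gains $\rho^{-1}$ otherwise.

The terms $\mu A\su'$, $\mu A\sq'$, $\mu A\sy'$ and $\mu A_x(\su''+\su)$ carry the
factor $\mu[\eta]\le\beta[\eta]^{-1}$ relative to the exponent of their equation.
If the mode keeps its sign, the bound is $\beta\rho$. If it changes sign, we lose
$\beta^{e_--e_+}=\beta^{-1-3\vt}$ but gain $\rho^{-1}$, and the bound is
$\beta^\vt$. The terms $\mu AQ'$, $\mu\overline{A\su'}$ and
$\mu A\overline{A\sy}$ are $O(\beta^{1/2-\vt})$ by $[\eta]\le1/\beta$.

Next,
\[
\mu^{-1}(E-E_0)=U'\su'+U\su+\tfrac\mu2(\su'^2+\su^2),
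\]
and $\su'$ is bounded in the norm of $\sq$. So are the nonzero modes of this
expression. For the terms with $U$ this holds since $[\eta]^{-5/2+1+3\vt}$ has
bounded integral over $|\eta|\le1/\beta$. In $\mu\su'^2$ there are three cases.
Modes of opposite signs give $\mu\beta^{-3-2\vt}\rho^{-1}=\beta^{2\vt}\le[\eta]^{-2\vt}$.
Modes of equal sign with an incoming factor give $\beta^{1+\vt}\rho$. Two
outgoing factors of equal sign have an outgoing output and give
$\mu\rho[\eta]^{3+2\vt}\le[\eta]^{1+\vt}$. Now
$\mu[\eta]^2\le\beta^\vt[\eta]^{\vt-1}$ gives the estimate of $E_{\ne}''$. Finally,
the transform of $\bar E-E_0$ is $O(\mu\beta^{-2\vt}\jb{\beta\eta}^{-N})$, which
is enough for $A(\bar E-E_0)'$.

\smallskip
(3) \emph{Existence.} For $(U,A,d)$ in a bounded set and small $\beta$, Neumann
series determine $\su,\sq,Q,\sy$. The modes $|n|\ge2$ of $A$ contribute
$O(\rho^{-2})$ to $Q$. The main parts of $\sq_{\pm1}$, $\su_{\pm1}$, $U$ and
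$E_0'$ have exponents $(-\frac12,0)$, $(-\frac32,0)$, $-4$ and $-\frac32$. These
are smaller by at least $\vt$ than required. Hence we make an error
$O(\beta^{\vt/2})$ if we restrict these parts to frequencies at most $1/\beta$
and there replace the damping factor in $\mathcal L^{-1}$ by $1$. Indeed, that
factor is $1+O((\beta\jb\xi+\beta\jb\eta)^{\vt/2})$.

Thus $(U,A,d)$ solves \eqref{zero}, with $\cK$ and $\cQ$ truncated to
$|\eta|\le1/\beta$, up to an analytic map which is $o(1)$ in $C^2$ on bounded
sets. The truncations converge in norm, and the solution of \eqref{zero} is
nondegenerate. The inverse function theorem gives a locally unique solution, at
which the linearization of \eqref{red} has an inverse bounded uniformly in $\mu$.
By uniqueness the solution is $\mathcal S$-invariant, so $d=0$.

\smallskip
(4) \emph{Regularity.} Now fix $\mu$, and use the norms
\[
|f|_s=\sum_{n,m}\sup_\eta\,(1+|n|^{1/3}+|m|+|\eta|)^s|\hat f| .
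\]
As in (1), $\mathcal L^{-1}$ gains two units. It gains three on $\Delta^{-1}f$
with $\ay f=0$, and on the product of a function of $x$ with a regular localized
coefficient. Give $\Delta w$, $a$, $\tilde\Omega_{\ne}$, $u$ the indices $s$,
$s+\frac13$, $s+\frac23$, $s+2$, with $s$ large. After inversion of $\mathcal L$,
each term of \eqref{lim} and of its linearization then gains at least $\frac13$
on the factor of highest frequency. Solutions in this space are therefore smooth
when the data are.

Decay in $z$ follows by induction. Solving for the term $z\pd_x$ gains one power
of $z$ for the nonzero modes. The zero modes of $u$ and $w$ are obtained from
these by $\Delta^{-1}$ with $m\ne0$. Lastly, $\pd_z\overline{\tilde\Omega}$ is
Schwartz and has integral zero.

\smallskip
(5) \emph{The linearized problem.} Work in the closure, for the norms of (4), of
functions with continuous compactly supported transforms. The linearized
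operator is the identity plus an operator with compact square, up to a finite
rank term. This follows from the gain in (4), because $\mathcal L^{-1}$ gives
equicontinuity in $\eta$ for $n\ne0$, and the zero modes can be expressed through
the others. So it is Fredholm of index zero. It splits into a block containing
$|m|\le1$ and one block for each $m\ge2$. It suffices that each block be
injective or have dense range.

The first block has dense range by (3). For $m\ge2$, the rescaling $z\mapsto mz$
gives the equations for $\su,\sq,Q,U$ in \eqref{red}, with $(\mu,A)$ replaced by
$(\mu m^3,A/m)$. Suppose $\mu m^3\le1$. If $m$ exceeds a constant $m_0$, then
$A/m$ is small and (2) gives dense range by a Neumann series. If $2\le m\le m_0$,
we argue as in (3), since $1-\cA m^{-2}\cK$ is invertible by Lemma \ref{eig}.
If $\mu m^3\ge1$, energy estimates for an element of the kernel give
\[
\mu m^4\|\nabla u\|_{L^2}\le\|\nabla\Delta w\|_{L^2}
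\le\|A_x\|_{L^\infty}\|\nabla u\|_{L^2},\qquad\nabla=(\pd_y,\pd_z).
\]
As $\mu m^4\ge\mu^{-1/3}$, the kernel is trivial.
\end{proof}

\subsection{Construction of approximate solutions}

Expand $(\bv,p,\Omega,d)$ in powers of $\ep^{1/2}$, starting from Proposition
\ref{p3}, and write $d\sim\sum\ep^{i/2}d_i$. On each of the sets $z<z'$ and
$z>z'$, the kernel $\mathcal G_n$ has a Taylor expansion in $\ep$. Its
coefficients, and its remainders for $|z|,|z'|\le M/4$, are polynomially bounded
in $n,z,z'$. In the last equation of \eqref{full} use
$\ep^{-1}\overline{b_1b_3}=-\int_z^\infty\overline{b_3\Omega}$. This is Schwartz
at every order, because the total integral vanishes. All other terms contain a
Schwartz factor. At each order we therefore get the linearized limit system with
Schwartz data, and Proposition \ref{p3} solves it.

Put $R=\ep^{-1/10}$. Truncate the series at an order which tends to infinity
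slowly enough as $\ep\to0$. Multiply $u,w,p,\Omega$ by $\chi(z/R)$, and recover
$v$ from the divergence condition. Define $\bb^a$ by \eqref{bs}, and cut $\psi$
off near the wall, where it is exponentially small. This gives
$\bu^a=\bb^a+\ep^{1/2}\bv^a$ and $d^a$, with negligible error. We record the
following properties, which also hold for all $x$-derivatives.
\begin{itemize}
\item[(a)] $\bv^a=(u^a,v^a,w^a)$ and $\Omega^a$ are supported in $|z|\le R$. They
converge in the Schwartz class to the solution of Proposition \ref{p3}.
\item[(b)] For $|z|\le4R$, and with all $z$-derivatives, $b_1^a=O(\ep)$ and
$b_3^a=a^\ep(x)+O(\ep R)$, where $a^\ep\to a$.
\item[(c)] $\ep^{-1}b_1^a$, $\bb^a_\perp$ and their $X$-gradients are
$O(e^{-c_0\ell})$ with $c_0>0$, and $|b_3^a|\lesssim\min(h,1)$. The mean
$\overline{b_1^a}$ is locally constant for $|z|>R$.
\end{itemize}

\subsection{Proof of Proposition \ref{p1}}

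It remains to compute $d_1$ and $d_2$. Data which respect $\mathcal S$ do not
contribute to $d$, so $d_1=0$. At order $\ep$, four kinds of terms break
$\mathcal S$, and two of them are harmless. The constant
$-\frac\ep2\int\bar\Omega$ in $b_1$ is absorbed by a translation in $z$. The term
$\kappa_nz'$ in \eqref{green} drops out, because integrating the limit equation
for $\Omega$ gives $\int z\Omega_n\,dz=0$. There remain $h-1$ and the term
$\kappa_nz$.

Accordingly, let
\[
h=1+\tau z,\qquad b_3=a+z\tilde a,\qquad b_1=-\pd_x^{-1}\tilde a,\qquad
\tilde a_n=\kappa_na_n,
\]
and put $\mathcal D=(z+b_1)\pd_x+b_3\pd_z$, $\Delta_h=\pd_zh\pd_z-1/h$. Let $u,w$
now denote the coefficients of $\cos y$. The streamwise vorticity is $\zeta\sin y$,
with $\zeta=\Delta_hw+(hu_x)_z$. The computation leading to \eqref{lim} gives
\begin{equation}\label{curv}
\begin{gathered}
\mathcal Du-\tilde au+w=\mu\Delta_hu,\\
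\mathcal D\zeta+\tilde a\zeta+h(u_x+w_z)_x-h^{-1}u\,\pd_xb_3=\mu\Delta_h\zeta,\\
\mathcal D\tilde\Omega-\mu(h\tilde\Omega)_{zz}=\mu(hE)_{zz}+\mu d\chi\cos x,\qquad
E=\tfrac12\Big(u_z^2+\frac{u^2}{h^2}-\frac{\tau uu_z}h\Big).
\end{gathered}
\end{equation}
Let a dot denote the first variation at $(\tau,\kappa_n)=0$. Then $d_2=\dot d$,
evaluated at $\tau=2$ and at the $\kappa_n$ of \eqref{green}. The variation is
odd under $\mathcal S$, so $\dot U$ is odd and $\dot A_1=0$.

We show that the variation is bounded in the norms of step (1), uniformly in
$\mu$. First, $z\su,z\sq,z\sy,zQ,zU$ obey the same bounds as $\su,\sq,\sy,Q,U$. To
see this, multiply \eqref{red} by $z$. The commutators are bounded data, so step
(3) bounds $(1-\cA\cK)(zU)$, with $\cK$ truncated, by $C+o(1)\|zU\|$. The
component along the kernel is bounded too, since $zU$ is bounded against any
fixed test function. The bounds for the other unknowns follow.

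Next, with $\Pi=\pd_zh\pd_x$, the unknown $\Delta_hw$ satisfies to first order
\[
(\mathcal D-\mu\Delta_h)\Delta_hw=\tau w_x+\mu\tau\Delta u_x+h^{-1}u\,\pd_xb_3
-\tilde a\zeta+[\Pi,\bb\cdot\nabla]u-\Pi(\tilde au).
\]
Hence the variation solves the linearization of \eqref{red} with data of three
types.
\begin{itemize}
\item Terms of \eqref{red} other than those with $\mathcal L$, with at most one
extra factor $z$, no extra $z$-derivative and a bounded number of extra
$x$-derivatives.
\item The terms $\pd_x\Delta^{-1}\sq$ and $\mu\Delta\su_x$ in the equation for
$\sq$, and $\mu A\int_z^\infty\overline{A\sy}$ in the equation for $\sy$. The
last is controlled by $\sy$ and $z\sy$, as $\int\overline{A\sy}\,dz=0$.
\item Viscous terms $\mu\pd_z^i(zf)$ and $\mu\pd_z^if$, $i\le2$, in the equation
for $f=\su,\sq,\sy$. For these, use $\mu[\eta]^2\le[\eta]^{-1}$.
\end{itemize}
All are bounded, provided the solution is estimated with a larger $N$ than its
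variation. Step (3) now gives the uniform bound.

We may thus let $\mu\to0$ in the sense of distributions. The conditions at
$\eta=+\infty$ persist because $e_-<0$. With $\kappa=\kappa_1$, the limit is the
first variation, at fixed $\cA$, of
\begin{equation}\label{cinv}
\begin{gathered}
z\Theta=W+(1+\kappa z)U'-\kappa U,\qquad q=\Delta_hW,\qquad\zeta=q-(h\Theta)',\\
z\zeta=h(\Theta-W')+(1+\kappa z)U/h,\\
-\Delta_h^3U=2\cA\,\Re\big[(1+\kappa z)(\Theta/h-\zeta')-2\kappa\zeta\big].
\end{gathered}
\end{equation}
The limit also satisfies
\[
iz\dot\sy_1=A_1(\dot E'+\kappa zE_0')+\tfrac12\dot d\chi,\qquad
\hat{\dot\sy}_1(0)=\hat{\dot\sy}_1(+\infty)=0,
\]
where $\dot E=U'\dot U'+U\dot U-\tau zU^2-\frac\tau2UU'$. Integrate the Fourier
transform over $\eta>0$. The right side is even in $z$, so the result is $\pi$
times its value at $z=0$. Therefore
\begin{equation}\label{d2}
\lim_{\mu\to0}d_2=-2\cA^{1/2}\dot E'(0).
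\end{equation}
The next lemma is also proved in the Appendix.

\begin{lemma}\label{sign}
Let $\tau>0$. The first variation of \eqref{cinv} with $\dot U$ odd satisfies
$\dot E'(0)<0$ if $\kappa=\tau/2$, and $\dot E'(0)>0$ if $\kappa=\tau/4$.
\end{lemma}

By \eqref{kap} and $\tau=2$, the limit \eqref{d2} is positive for a small
$\alpha_1$ and negative for a large $\alpha_2$. Fixing these and taking $\mu_0$
small proves Proposition \ref{p1}.\qed

\section{Existence of travelling waves}

Suppose that Proposition \ref{p2} fails. Then there is a sequence $\ep\to0$, with
$(\alpha,\mu)$ convergent, and there are $(\bu,d)$ with
$\|\bu\|_{H^{s_0+2}}+|d|=1$ for which $\mathbf f$ and $\mathcal P(\bu)$ are
negligible. We omit negligible errors from now on. By interpolation, a part of
$\bu$ which is negligible in $L^2$ is negligible in $H^{s_0+1}$. By Stokes
regularity,
\begin{equation}\label{low}
\|\bu\|_{L^2}+|d|\ge\ep^C .
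\end{equation}
Split $\bu=\bb+\ep^{1/2}\bv$ and define $\Omega$ as before. These solve the
linearization of \eqref{full}. Constants may now depend on $\mu$.

\subsection{Localization}

\begin{lemma}\label{loc}
The functions $\bv$ and $\Omega$, and the non-axisymmetric part of the pressure,
are negligible for $|z|\ge2R$. Moreover, $\bb$ is given by \eqref{bs}.
\end{lemma}

\begin{proof}
We treat each component of $\{|z|>R\}$ separately. Let $\chi_1,\chi_2$ be radial
cut-offs supported there, equal to $1$ near the wall or the axis, with $\chi_2=1$
on the support of $\chi_1$. It suffices to bound a norm cut off by $\chi_1$ by a
positive power of $\ep$ times the same norm cut off by $\chi_2$, since this can
be iterated any fixed number of times. Put
\[
\|f\|_n^2=\int|\nabla_Xf|^2+(\delta^2n^2+|nz|)|f|^2\,dX .
\]
As $z$ has one sign, the quadratic form of $inz+\mu\delta^2n^2-\mu\Delta_X$ is
comparable in modulus to $\|f\|_n^2$. If $\ay f=0$, then
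$\|f/\ell\|_{L^2}\le\|f\|_n$. In that case
$\mathcal Cf=|X|(\pd_\theta^{-1}f)e_\theta$ satisfies $\dv_X\mathcal Cf=f$ and
$\|\mathcal Cf\|_n\lesssim\|\ell f\|_n$. We test the $n$-th mode of the equation,
in the metric $\delta^{-2}dx^2+|dX|^2$, with the divergence free fields
\begin{gather*}
T_1=\chi_1^2\bv_n-(in)^{-1}(\nabla\chi_1^2\cdot\bv_{\perp,n})e_1,\qquad
T_2=\big(\chi_1^2u_n,\,-in\,\mathcal C(\chi_1^2u_n)\big),\\
T_3=\big(0,\ \chi_1^2\bv_{\perp,n}-\mathcal C\dv_X(\chi_1^2\bv_{\perp,n})\big).
\end{gather*}
They vanish on the wall, so the pressure disappears. For $T_1$, the corrector and
the term $we_1$ have relative size at most
\begin{equation}\label{rel}
C\sup\big(|\nabla\chi_1|+\ell/|z|\big)\big/(\ep|n|).
\end{equation}
The field $T_1$ can also be formed with $\bb$ in place of $\bv$. Let
$\ell_0=R^{c_1}$, where $c_1>0$ is a small absolute constant.

(1) For $\ell\ge\ell_0$ the field $\bb^a$ is negligible, and \eqref{rel} is
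$O(1/\ell_0)$. Hence the modes $n\ne0$ of $\bu$ are negligible for
$\ell\ge2\ell_0$. For $\bv_0$ use $T_3$ and then $T_2$, where the gain is
$\ell|\nabla\chi_1|\lesssim\ep$. For $\bar\Omega$ use the last equation of
\eqref{full}. From now on $\ell\le2\ell_0$, and $\lesssim$ allows fixed powers of
$\ell_0$.

(2) Call $n$ high if $\ep|n|\ge R^{-1/2}$, and low otherwise. Let
$\omega_n=1/\delta$ for high $n$ and $\omega_n=\jb n$ for low $n$, and put
\[
\mathcal E_i^2=\sum_n\omega_n^2\|\chi_iu_n\|_n^2+\|\chi_i\bv_{\perp,n}\|_n^2 .
\]
The terms containing $\bb^a$ contribute $\lesssim R^{-1/2}\mathcal E_2^2$ to each
of the estimates below. Indeed, $b_1^a\pd_x$ has relative size $\ep$. By (c), the
other coefficients have zero $x$-average, so one of the two modes involved has
$n\ne0$. After an integration by parts it carries no derivative, and it gains
$(|n|R)^{-1/2}$. This gain also covers the jump of $\omega_n$ between low and
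high modes.

For high $n$, \eqref{rel} is $O(R^{-1/2})$, so $T_1$ bounds this part of
$\mathcal E_1^2$ by $R^{-1/2}\mathcal E_2^2$. For low $n\ne0$, test with
$\delta^2n^2T_2$. The term $we_1$ and the corrector have relative sizes $R^{-1}$
and $\delta^2n^2\lesssim R^{-1}$. Thus
$\sum n^2\|\chi_1u_n\|_n^2\lesssim R^{-1/2}\mathcal E_2^2$. Since
$\dv_X\bv_{\perp,n}=-inu_n$, the field $T_3$ then gives
$\sum\|\chi_1\bv_{\perp,n}\|_n^2\lesssim R^{-1/4}\mathcal E_2^2$ over all low $n$.
Finally, $T_2$ gives
$\|\chi_1u_0\|_0\lesssim\|\chi_1\bv_{\perp,0}\|_0+R^{-1/4}\mathcal E_2$. Hence
$\mathcal E_1\lesssim R^{-1/8}\mathcal E_2$, which proves the claim for $\bv$.
The pressure is recovered from the azimuthal equation.

(3) For $|z|>R$ we have
\[
\big((z+b_1^a)\pd_x+b_3^a\pd_z\big)\Omega=\mu(h\Omega)_{zz}+\mu\delta^2\Omega_{xx},
\qquad\mu(h\bar\Omega)_z=\overline{b_3^a\Omega}.
\]
Integrate the second equation from the axis or from the wall. By (c),
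\[
\|\chi_1\ell\,b_3^a\bar\Omega_z\|_{L^2}\lesssim\|\chi_2\ell\,\Omega_{\ne}\|_{L^2}.
\]
Now test the modes $n\ne0$ of the first equation with $\chi_1^2h\Omega_n$. The
energy is $\sum\int|(h\Omega_n)_z|^2+|nz|h|\Omega_n|^2$, and every error gains at
least $R^{-1/2}$. This proves the claim for $\Omega$. The stream function in
\eqref{bs} is then negligible on the wall, so it agrees with that of $\bb$.
\end{proof}

\subsection{Proof of Proposition \ref{p2}}

Cut off $\bv,p,\Omega$ to $|z|\le3R$, and regard $\Phi=(\bv,\Omega_{\ne})$ as a
function on $\T^2\times\R$. Let $\Delta_\delta=\delta^2\pd_x^2+\Delta$ and
$\nabla^\delta=(\delta^2\pd_x,\pd_y,\pd_z)$. The equations take the form
\begin{equation}\label{inner}
(z\pd_x-\mu\Delta_\delta)\Phi+(we_1+\nabla^\delta p,\,0)=\mathcal R,\qquad
\Delta_\delta p=\dv\mathcal R_\bv-2w_x .
\end{equation}
Here $\mathcal R$ collects the terms with $\bu^a$ or $d$, and the curvature terms,
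which come from $h\ne1$.

\smallskip
(1) \emph{Weights.} We use a Fourier weight which is monotone along the shear, in
the spirit of \cite{BGM}. For $\xi=(n,m,\eta)$, let
\begin{gather*}
K=\jb{\delta n,m},\quad r=\jb{\delta n,m,\eta},\quad\omega=1+\frac{|n|}K,\quad
\Lambda^2=r^2+\frac{|n|}r,\\
\cW=\jb\xi^s\exp\Big(10\,\mathrm{sgn}(n)\int_0^\eta\big(r^{-1}-\jb\xi^{-1}\big)d\eta'\Big),\\
|\Phi|_*^2=\omega^2|\hat u|^2+|\hat v|^2+|\hat w|^2
+\frac\omega{\alpha r^2}|\hat\Omega_{\ne}|^2,\qquad
\|\Phi\|_{(i)}=\big\|\Lambda^i\cW|\Phi|_*\big\|_{L^2_\xi}.
\end{gather*}
Here $s$ is a large absolute constant, and $s_0$ is chosen much larger. The
exponential lies between fixed powers of $\jb n$. Under a shift $\xi\mapsto\xi+\xi'$,
each weight changes by a factor at most $C\jb{\xi'}^C$, uniformly in $\ep$. By
(a), (b) and Young's inequality, multiplication by our coefficients is therefore
bounded for all these weights. We shall use
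\begin{equation}\label{wt}
\omega\lesssim\min(\jb n,1/\ep),\qquad\jb n\lesssim\Lambda^3,\qquad
\ep^{1/2}|n|\lesssim\Lambda^2 .
\end{equation}

The divergence condition gives $r|\hat w|\le\sqrt3K|\Phi|_*$. Hence $we_1$ and
$2\nabla^\delta\Delta_\delta^{-1}w_x$ together have $*$-size at most
$(1+8|n|/r)|\Phi|_*$. The projection
$\mathbb P=1-\nabla^\delta\Delta_\delta^{-1}\dv$, acting on the first component of
$\Phi$, is bounded for $|\cdot|_*$. In the energy identity, $z\pd_x=-n\pd_\eta$
contributes at least $(9|n|/r-C)|\Phi|_*^2$. Thus
\begin{equation}\label{en}
c_2\|\Phi\|_{(1)}^2\le C\|\Phi\|_{(0)}^2+\Re(\mathbb P\mathcal R,\Phi)_{(0)},
\qquad c_2>0 .
\end{equation}
From \eqref{inner} we also get
\begin{equation}\label{graph}
\|\nabla^\delta p\|_{(-1)}+\|z\pd_x\Phi\|_{(-1)}\lesssim
\|\Phi\|_{(1)}+\|\mathcal R\|_{(-1)} .
\end{equation}

(2) \emph{The field $\bb$.} Let $\chi^\flat$ be the multiplier $\chi(r/C_0)$, with
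$C_0$ such that it equals $1$ for $r\le2$. Let $P=\Delta_\delta^{-1}(1-\chi^\flat)$.
Both have rapidly decaying kernels in $z$. On $|z|\le4R$,
\[
(\pd_z^2+\delta^2h^{-1}\pd_x^2)P+\chi^\flat=1+(h^{-1}-1)\delta^2\pd_x^2P=1+O(\ep R).
\]
By a Neumann series, $\psi=\ep P\Omega'-\mathcal G\chi^\flat\Omega'$, where
$\Omega'=(1+O(\ep R))\Omega_{\ne}$ is localized in $|z|\le4R$. Write
correspondingly $\bb_{\ne}=\bb^\sharp+\bb^\flat$.

Relative to $|\Phi|_*$, the field $\bb^\sharp$ has $*$-size
$\ep\omega^{1/2}\lesssim\min(\ep^{1/2},\omega^{-1/2})$. In $\bb^\flat$ only modes
with $\ep|n|\lesssim1$ occur. The bounds $|\mathcal G_n|\lesssim1/|n|$ and
$|\pd_z\mathcal G_n|\lesssim\ep$ show that $\ep^{-1}b^\flat_{1,n}$ and
$b^\flat_{3,n}$, with their $z$-derivatives, are bounded on $|z|\le R$ by
$C\|\chi^\flat\Omega_n'\|_{L^1_z}$. Let $\mathsf b$ be the $\ell^2$ norm in $n$ of
$|n|\cW(n,0,0)\|\chi^\flat\Omega_n'\|_{L^1_z}$. On the support of $\chi^\flat$ we
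have $\Lambda^2\asymp\omega\asymp|n|$. So the inequality
$\|f\|_{L^1}^2\lesssim\|f\|_{L^2}\|zf\|_{L^2}$ gives
\begin{equation}\label{bflat}
\mathsf b^2\lesssim\|\Phi\|_{(1)}\big(\|\Phi\|_{(1)}+\|z\pd_x\Phi\|_{(-1)}\big).
\end{equation}

The mean satisfies
\[
\mu(h\bar\Omega)_z=\pd_z\overline{\ay{u^aw+uw^a}}+\overline{b_3^a\Omega+b_3\Omega^a}.
\]
Hence $\|\bar\Omega_z\|_{H^s}\lesssim\|\Phi\|_{(1)}+\mathsf b$. Undifferentiated,
$\bar\Omega$ occurs in $\mathcal R$ only with a factor $\ep$. Since it is
supported in $|z|\le3R$, these terms and those with $\bar b_1$ are $O(\ep R^2)$.

\smallskip
(3) \emph{The right side.} We list the $*$-sizes of the terms of $\mathcal R$
relative to $|\Phi|_*$, using \eqref{wt}.
\begin{itemize}
\item The curvature terms have size $\ep R^2\Lambda^2$, apart from a term
$O(\ep R^2)\nabla^\delta p$. The terms with $b_1^a$ have size
$\ep R^2\jb n\lesssim\ep^{1/2}R^2\Lambda^2$.
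\item The terms in which $\pd_y$ or $\pd_z$ falls on the unknown have size
$r\le\Lambda$.
\item The terms in which the derivative falls on $\bv^a$, $\Omega^a$ or $b_3^a$
have size $\omega^{1/2}\lesssim\Lambda^{3/2}$.
\item The terms with $\bb^\flat$, $\bar\Omega$ or $d$ are bounded in
$\|\cdot\|_{(0)}$ by $C(\|\Phi\|_{(1)}+\mathsf b+|d|)$.
\end{itemize}
In the second and third items, the outer $\rot$ in the equation for $\Omega$ is
compensated by the factor $1/r$ in the norm. What remains is transport by the
streak,
\[
\mathcal T=\Big(\ep^{1/2}\big(u^a\bv_x-\ay{u^a\bv_x}\big)+u^a\bb^\sharp_x,\ \
\rot\ay{u^a\bv_x}\Big),
\]
with $h=1$ in $\rot$. It has size $\ep^{1/2}|n|+|n|^{1/2}\lesssim\Lambda^2$.

With \eqref{graph} and \eqref{bflat}, these bounds give
$\mathsf b+\|z\pd_x\Phi\|_{(-1)}\lesssim\|\Phi\|_{(1)}+|d|$. By \eqref{low}, we may
renormalize so that
\begin{equation}\label{norm}
\|\Phi\|_{(1)}+|d|=1,
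\end{equation}
and negligible errors stay negligible. Then $\mathcal R+\mathcal T$ is the sum of
a term bounded in $\|\cdot\|_{(-1/2)}$ and a term which is $o(1)$ in
$\|\cdot\|_{(-1)}$. The same holds for the part $|n|\le\ep^{-5/4}$ of
$\mathcal T$, because there $\ep^{1/2}|n|\lesssim\ep^{1/12}\Lambda^2$.

For $|n|>\ep^{-5/4}$, the term $\mathcal T$ is not small, but it is almost
skew-symmetric. Up to an arbitrarily small error, we may assume that $u^a$ has
bounded frequencies. In this zone $K\to\infty$. Hence, under a bounded shift of
$\xi$, the symbols $\cW$, $\omega$, $n$ and $\mathbb P$ change by a relative amount
$o(1)$. Moreover, $\omega\delta\to1$ for $m=0$. So the $*$-product of
$\rot\mathbf g$ with $\Omega$ equals that of $\mathbf g$ with $\bb^\sharp$, up to a
relative $o(1)$. Let $\mathbf V$ be the part of $\bv+\ep^{-1/2}\bb^\sharp$ in this
zone. Since $\ay{u^a}=0$, the zone contributes
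\[
\ep^{1/2}\,\Re(u^a\pd_x\mathbf V,\mathbf V)_{(0)}+o(1)
\]
to $\Re(\mathbb P\mathcal T,\Phi)_{(0)}$. Symmetrize in the two frequencies. As
$u^a$ is real, only differences of $n\cW^2$ and $n\omega^2\cW^2$ remain, and the
result is $o(1)$ by \eqref{wt}. Therefore \eqref{en} gives
\begin{equation}\label{gard}
\|\Phi\|_{(1)}^2\le C\|\Phi\|_{(1/2)}+o(1).
\end{equation}

(4) \emph{Passage to the limit.} For $n\ne0$, the bound on $z\pd_x\Phi$ shows that
$\hat\Phi(n,m,\cdot)$ is bounded in $H^1_{\rm loc}$. Along a subsequence it
converges locally uniformly, the zero modes converge weakly, and $d$ converges.
By (2), $b_{3,n}\to ing_n\lim\hat\Omega_n(0)$. The limit solves the homogeneous
linearization of \eqref{lim}, and $\Im a_1=0$ because $\mathcal P(\bu)\to0$. As
$s$ is large, it lies in the space used in steps (4) and (5) of Proposition
\ref{p3}. For $n\ne0$ this follows from the Sobolev inequality in $\eta$, and for
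$n=0$ from the equations. Hence the limit is zero, and $d\to0$.

Thus the modes $n\ne0$ tend to zero strongly at bounded frequencies. So does
$\bv_0$, since its equation is triangular and is forced, up to $o(1)$, only by
those modes. As $\Lambda\gtrsim\jb\xi^{1/3}$, it follows that
$\|\Phi\|_{(1/2)}\to0$. Now \eqref{gard} contradicts \eqref{norm}.\qed

\subsection{Proof of Theorem \ref{thm}}

Given a small $\nu$, let $M$ be the least integer with
$\nu M^3k^3\ge\alpha_1^4\mu_0$. Then $\nu\asymp M^{-3j-3}$. For
$\alpha\in[\alpha_1,\alpha_2]$, the number $\mu$ in \eqref{par} stays in a fixed
compact subset of $(0,\mu_0]$.

Consider \eqref{sc} together with $\mathcal P(\bu-\bu^a)=0$. Its linearization in
$(\bu,d)$ is a compact perturbation of the Stokes operator, with one more unknown
and one more equation. It has index zero, so by Proposition \ref{p2} it has an
inverse of norm at most $\ep^{-C}$. The quadratic term is bounded by a power of
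$1/\ep$, and the error of $(\bu^a,d^a)$ is negligible. The contraction principle
gives an exact solution $(\bu,d)$ at negligible distance from $(\bu^a,d^a)$.

In the original variables the domain does not depend on $\alpha$, so this
solution is continuous in $\alpha$. By Proposition \ref{p1}, $d>0$ at $\alpha_1$
and $d<0$ at $\alpha_2$. Hence $d=0$ for some $\alpha$. This gives a travelling
wave of \eqref{ns}, which is smooth by elliptic regularity.

It depends on $x_*$ because $a_1\ne0$, and it is not axisymmetric because $U\ne0$.
By (a) and (c),
\[
|\bu_*-\bu_P|\lesssim r_0^2\ep^{3/2}\asymp\nu^{\frac23-\frac1{6j+6}},\qquad
|\nabla(\bu_*-\bu_P)|\lesssim r_0\ep^{1/2}\asymp\nu^{\frac13-\frac1{6j+6}} .
\]
The choice of $j$ completes the proof.\qed

\section{Appendix}

We prove Lemmas \ref{eig} and \ref{sign}. Put $\eta=\tan\varphi$, $t=\cos2\varphi$
and $\sigma=\sin2\varphi$. Integrals without a stated variable are taken in
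$\varphi$ over $(0,\pi/2)$.

\begin{proof}[\bf Proof of Lemma \ref{eig}]
(1) \emph{Reduction.} Write $\widehat{\Re q}=-iS$ and $\widehat{\Re\Theta}=H$. By
\eqref{inv}, $S_\eta=(1-\eta^2)\hat U$ and $H_\eta=S/(1+\eta^2)+\eta\hat U$. The
equation $U=\cA\cK U$ becomes $\hat U=2\cA G\cos^4\varphi$, where
\begin{equation}\label{ode}
H_\varphi=S+\cA\sigma G,\qquad S_\varphi=2\cA tG,\qquad G=tH-\tfrac12\sigma S .
\end{equation}
Note that $G_\varphi=-2\sigma H$. The pair $(H,S)$ is the mean of the primitives
vanishing at $\eta=+\infty$ and at $\eta=-\infty$. So the boundary conditions are
\[
S(\tfrac\pi2)+S(-\tfrac\pi2)=0,\qquad H(\tfrac\pi2)+H(-\tfrac\pi2)=\pi S(\tfrac\pi2).
\]

From now on $(H,S,G)$ and $(H^o,S^o,G^o)$ denote the solutions of \eqref{ode}
with $(H,S)(0)=(1,0)$ and $(H^o,S^o)(0)=(0,1)$. They correspond to even and odd
$U$, and their Wronskian is $1$. The system is invariant under
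$\varphi\mapsto\frac\pi2-\varphi$, $(H,S,G)\mapsto(H,-S,-G)$. It follows that
\[
T:=H(\tfrac\pi2)=S^o(\tfrac\pi2)=(2HS^o-1)(\tfrac\pi4),\qquad
\Gamma:=S(\tfrac\pi2)=2HS(\tfrac\pi4).
\]
Thus odd eigenfunctions occur exactly when $T=0$, and even ones exactly when
\[
F:=\tfrac\pi2\Gamma-T=1+\big(H(\pi S-2S^o)\big)(\tfrac\pi4)=0 .
\]
The two cannot occur together, so the eigenspaces are one-dimensional. For two
functions $U,U^*$, \eqref{inv} gives
\[
\int U^*(\Theta''+\Theta-q')\,dz=\int(Wq^*+U'q^*+qU^{*\prime})\,dz,
\]
where the integrals are defined by Parseval's formula. This expression is
symmetric. So $\cK$ is symmetric for the positive form $-\int U\Delta^3U\,dz$,
and its nonzero eigenvalues are algebraically simple.

\smallskip
(2) \emph{Positivity.} For an even eigenfunction,
\[
\cQ(U)=-\frac1{8\pi}\iint|\xi+\eta|(1-\xi\eta)\hat U(\xi)\hat U(\eta)\,d\xi\,d\eta
=-\frac1\pi\int_0^\infty\eta\hat US\,d\eta=-\frac\cA\pi\int\sigma GS .
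\]
The function $(H-tG)S$ vanishes at $0$ and $\pi/2$, and by \eqref{ode}
\[
\big((H-tG)S\big)_\varphi=(1+\sigma^2)S^2+2\cA\sigma^2G^2+(2\cA+4)\sigma GS .
\]
Hence $\cQ(U)>0$ whenever $\cA>0$.

\smallskip
(3) \emph{Location of the eigenvalues.} Let $\lambda=\cA/2$. As a function of $t$,
$G$ satisfies $G_t=H$ and
\[
(1-t^2)(G_{tt}+\lambda G)+tG_t-G=0 .
\]
Therefore $G$ and $G^o$ have the form $\sum c_i(1-t)^i$, where
\begin{equation}\label{rec}
(i+1)(2i-1)c_{i+1}=(i-1)^2c_i-\lambda(2c_{i-1}-c_{i-2}).
\end{equation}
For $G$ we have $i=0,1,\dots$ and $c_0=1$. For $G^o$ we have
$i=\frac32,\frac52,\dots$ and $c_{3/2}=-\sqrt2/3$. At $\varphi=\pi/4$,
$H=-\sum ic_i$ and $S=-2\sum c_i$.

For $0\le\lambda\le7.28$ and $i\ge14$, a bound $|c_i|\le C(0.7)^i$ on three
consecutive terms propagates by \eqref{rec}. For the values of $\lambda$ used
below, the terms with $i>17$ thus contribute less than $3\cdot10^{-4}$ to
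$\sum i|c_i|$. Summation gives the following values at $\pi/4$, with error at
most $10^{-3}$.
\[
\begin{array}{c|rrr|c}
\lambda&H&S&S^o&\text{sign of }F\\ \hline
0.21&1.273&0.323&0.972&-\\
0.29&1.370&0.442&0.962&+\\
7.26&-0.060&4.660&0.297&+\\
7.28&-0.080&4.659&0.295&-
\end{array}
\]
Choose a zero $\lambda_*\in(7.26,7.28)$ of $F$, and put $\cA=2\lambda_*$.

The argument of $(H+iS)(\pi/2)$ is zero at $\lambda=0$. It increases strictly
with $\lambda$, because $(H\pd_\cA S-S\pd_\cA H)_\varphi=2G^2$. If it exceeds
$\pi/2$, then $G$ has two zeros in $(0,\pi/2)$, since the vector $(t,-\sigma/2)$
turns by $-\pi$. But $f=(1-t^2)^{-1/4}G$ solves $f_{tt}+(\lambda-V_0)f=0$ on
$(-1,1)$, with
\[
V_0=\frac1{1-t^2}+\frac{2+3t^2}{4(1-t^2)^2}>0 .
\]
By Sturm comparison, two zeros require $\lambda>\pi^2/4$. So for
$0<\lambda\le2$ the argument lies in $(0,\pi/2)$. In this range $T\ne0$, and $F$
has only one zero, which lies in $(0.21,0.29)$. Since
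\[
\lambda_*/4<2,\qquad\lambda_*/25>0.29,\qquad\lambda_*/36<0.21,
\]
no $m^2/\cA$ with $m\ge2$ is an eigenvalue.
\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{sign}]
The quantity $\dot E'(0)$ is quadratic in $U$, so we may normalize $H(0)=1$.

(1) \emph{Removal of the variable coefficients.} The coordinate
$\tau^{-1}\log h$ is conformal. With respect to it,
$\Delta_h^3\,h=h^{-2}\Delta^3+O(\tau^2)$. This suggests the substitution
\begin{align*}
\dot U&=\tilde U+\tau(zU-\tfrac12z^2U'),&
\dot q&=\tilde q+\kappa(U''+U)+\tau\big(\Theta-\tfrac12z(zq)'\big),\\
\dot W&=\tilde W+\kappa U+\tfrac\tau2(zW-z^2W'),&
\dot\Theta&=\tilde\Theta+\kappa U'+\tfrac\tau2\big(W-z(z\Theta)'\big).
\end{align*}
It preserves the conditions at $\eta=+\infty$. Let $V=\Theta-W'$. By \eqref{inv},
the first variation of \eqref{cinv} becomes
\begin{gather*}
z\tilde q=\tilde U''+\tilde U+\tau U',\qquad
\Delta\tilde W=\tilde q+\tau V+2\kappa U,\qquad
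z\tilde\Theta=\tilde W+\tilde U'+\tau U,\\
-\Delta^3\tilde U=2\cA\,\Re\big[\tilde\Theta''+\tilde\Theta-\tilde q'-2\tau V'+2\kappa W\big].
\end{gather*}
Since $U''(0)+U(0)=\Gamma/\pi$, we have
\begin{equation}\label{Ep}
\dot E'(0)=\frac\Gamma\pi\tilde U'(0)+\frac\tau2U(0)\Big(\frac\Gamma\pi-U(0)\Big),
\qquad\pi U(0)=\cA\int G+\frac\Gamma2 .
\end{equation}

(2) \emph{Explicit solution.} Put $\widehat{\Re\tilde q}=S_1$,
$\widehat{\Re\tilde\Theta}=iH_1$ and $\hat{\tilde U}=2i\cA G_1\cos^4\varphi$. Then
\begin{align*}
G_1&=tH_1-\tfrac\sigma2S_1-\tau\sigma(H+\tfrac\sigma2S)+\tfrac\kappa2(1+t)^2S,\\
\pd_\varphi S_1&=2\cA tG_1+\tau\cA\sigma G,\\
\pd_\varphi H_1&=S_1+\cA\sigma G_1+\tau(H+\tfrac\sigma2S)
+\cA\big(\kappa(1+t)^2-\tau(1+t)\big)G,
\end{align*}
with $H_1(0)=S_1(\pi/2)=0$. The solution is unique because $T\ne0$. Substitution,
with $T=\pi\Gamma/2$, shows that it is
\[
H_1=\mathsf pH-\tfrac\tau4(1+t)S+(\tfrac\tau2-\mathsf p_0)H^o,\qquad
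S_1=\mathsf pS-\tfrac\tau2H+(\tfrac\tau2-\mathsf p_0)S^o,
\]
where $\mathsf p_0=\kappa\cA+\tau(\frac12-\frac58\cA)$ and
\[
\mathsf p=\mathsf p_0\varphi+\cA\sigma\Big[\kappa\Big(\frac56+\frac t2+\frac{t^2}6\Big)
-\frac\tau2\Big(\frac23-\frac t8-\frac{t^2}6\Big)\Big].
\]

We need $\tilde U'(0)=-\frac\cA\pi\int\sigma G_1$. For a polynomial $f(t)$,
integration by parts in \eqref{ode} gives
\[
\cA\int\sigma^2fG=\int(2\sigma^2f_t-4tf)H+2fG,\qquad
\int\sigma^2fH=\int(tf-\sigma^2f_t)G .
\]
Also $\sigma S=2(tH-G)$. Integrating $((1+t)S)_\varphi$ and using the first rule
with $f=1$ gives $\int tH=-\frac\pi2U(0)$. Put $\mathcal J_0=\int\sigma G^o$ and
$\mathcal J_1=\int\varphi\sigma G$. These rules yield
\begin{equation}\label{Ut}
\begin{split}
\frac\pi\cA\tilde U'(0)={}&\mathsf p_0(\mathcal J_0-\mathcal J_1)-\frac\tau2\mathcal J_0
-\pi\Big(\kappa-\frac\tau4\Big)U(0)\\
&-\Big(\frac\kappa3+\frac\tau6\Big)\int G
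+\frac{3\tau}4\Big(\int H-\frac\Gamma{2\cA}\Big).
\end{split}
\end{equation}

(3) \emph{Evaluation.} The reflection symmetry gives
\begin{gather*}
G(\tfrac\pi2-\varphi)=\Gamma G^o-TG,\qquad H(\tfrac\pi2-\varphi)=TH-\Gamma H^o,\\
G^o(\tfrac\pi2-\varphi)=TG^o-\frac{T^2-1}\Gamma G .
\end{gather*}
So only integrals over $(0,\pi/4)$ are needed. The numbers
$\iota_i=\int_0^{\pi/4}(1-t)^id\varphi$ satisfy $\iota_0=\pi/4$,
$\iota_{1/2}=\sqrt2-1$ and $(i+1)\iota_{i+1}=(2i+1)\iota_i-\frac12$.

At $\lambda=7.27$, the coefficients of $G$ are
\begin{gather*}
1,\ -1,\ -7.27,\ 1.6156,\ 5.2449,\ -0.8325,\ -1.4414,\\
0.1844,\ 0.2072,\ -0.0223,\ -0.0182,\ 0.0017,\ 0.0011,\ \dots
\end{gather*}
Those of $G^o$ are $-\sqrt2/3$ times
\[
1,\ 0.05,\ -1.0305,\ 0.0038,\ 0.3499,\ -0.0071,\ -0.0586,\ 0.0014,\ 0.0058,\ \dots
\]
To pass to $\lambda_*$, let $D_i=|c_i(\lambda_*)-c_i(7.27)|$. It vanishes for the
first two terms of each series, and \eqref{rec} gives for the others
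\[
(i+1)(2i-1)D_{i+1}\le(i-1)^2D_i+7.28(2D_{i-1}+D_{i-2})+0.01\,|2c_{i-1}-c_{i-2}| .
\]
Summing the series and this majorant gives the following enclosures at
$\lambda_*$.
\[
\begin{array}{c|c|c|c}
\text{quantity}&\text{series}&\text{even solution}&\text{odd solution}\\ \hline
S(\pi/4)&-2\sum c_i&4.66\pm0.15&0.296\pm0.006\\
\int_0^{\pi/4}G&\sum c_i\iota_i&-0.1993\pm0.007&-0.0623\pm0.0005\\
\int_0^{\pi/4}\sigma G&\sum\frac{c_i}{2i+2}&-0.3864\pm0.007&-0.0548\pm0.0005\\
\int_0^{\pi/4}(\frac\pi4-\varphi)\sigma G&\sum\frac{c_i\iota_{i+1}}{2i+2}
&-0.0046\pm0.001&-0.0103\pm0.0005\\
\int_0^{\pi/4}H&-\sum ic_i\iota_{i-1}&2.325\pm0.04&0.121\pm0.002
\end{array}
\]

Since $F=0$, we have $\Gamma=-2/(\pi-2S^o/S)$, evaluated at $\pi/4$. Thus
$\Gamma=-0.6635\pm0.002$. With $T=\pi\Gamma/2$, we obtain
\begin{gather*}
\int G=-0.366\pm0.017,\qquad\int H=-0.018\pm0.012,\qquad U(0)=-1.80\pm0.09,\\
\mathcal J_0=-0.048\pm0.006,\qquad\mathcal J_1=-0.585\pm0.014 .
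\end{gather*}

Take $\tau=1$. The second term of $\dot E'(0)$ in \eqref{Ep} lies in
$(-1.6,-1.2)$, and $\cA\Gamma/\pi^2\in(-0.99,-0.97)$. The right side of
\eqref{Ut} lies in $(0.7,1)$ for $\kappa=\frac12$, and in $(-2.7,-2.4)$ for
$\kappa=\frac14$. Hence $\dot E'(0)<0$ in the first case, while in the second
\[
\dot E'(0)>0.97\cdot2.4-1.6>0 .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, On the stability
threshold for the 3D Couette flow in Sobolev regularity, \emph{Ann. of Math.}
185 (2017).

\bibitem{BHS} H. M. Blackburn, P. Hall and S. J. Sherwin, Lower branch equilibria
in Couette flow: the emergence of canonical states for arbitrary shear flows,
\emph{J. Fluid Mech.} 726 (2013).

\bibitem{CWZ} Q. Chen, D. Wei and Z. Zhang, Linear stability of pipe Poiseuille
flow at high Reynolds number regime, \emph{Comm. Pure Appl. Math.} 76 (2023).

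\bibitem{Cr} A. D. D. Craik, Wave-induced longitudinal-vortex instability in
shear flows, \emph{J. Fluid Mech.} 125 (1982).

\bibitem{FE} H. Faisst and B. Eckhardt, Traveling waves in pipe flow,
\emph{Phys. Rev. Lett.} 91 (2003).

\bibitem{GD} D. G\'erard-Varet and E. Dormy, On the ill-posedness of the Prandtl
equation, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{HS} P. Hall and F. T. Smith, On strongly nonlinear vortex/wave
interactions in boundary-layer transition, \emph{J. Fluid Mech.} 227 (1991).

\bibitem{JC} D. D. Joseph and S. Carmi, Stability of Poiseuille flow in pipes,
annuli, and channels, \emph{Quart. Appl. Math.} 26 (1969).

\bibitem{LWY} C.-J. Liu, Y.-G. Wang and T. Yang, On the ill-posedness of the
Prandtl equations in three space dimensions, arXiv:1412.2843.

\bibitem{Nag} M. Nagata, Three-dimensional finite-amplitude solutions in plane
Couette flow: bifurcation from infinity, \emph{J. Fluid Mech.} 217 (1990).

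\bibitem{Nak} N. Nakamura, Two-dimensional mixing, edge formation, and
permeability diagnosed in an area coordinate, \emph{J. Atmos. Sci.} 53 (1996).

\bibitem{OTHO} O. Ozcakir, S. Tanveer, P. Hall and E. A. Overman, Travelling wave
states in pipe flow, \emph{J. Fluid Mech.} 791 (2016).

\bibitem{Re} O. Reynolds, An experimental investigation of the circumstances
which determine whether the motion of water shall be direct or sinuous, and of
the law of resistance in parallel channels, \emph{Phil. Trans. R. Soc.} 174
(1883).

\bibitem{SB} F. T. Smith and R. J. Bodonyi, Amplitude-dependent neutral modes in
the Hagen--Poiseuille flow through a circular pipe, \emph{Proc. R. Soc. Lond. A}
384 (1982).

\bibitem{Wa} F. Waleffe, On a self-sustaining process in shear flows,
\emph{Phys. Fluids} 9 (1997).

\bibitem{WX} Y. Wang and C. Xie, Uniform structural stability of
Hagen--Poiseuille flows in a pipe, \emph{Comm. Math. Phys.} 393 (2022).

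\bibitem{WK} H. Wedin and R. R. Kerswell, Exact coherent structures in pipe flow:
travelling wave solutions, \emph{J. Fluid Mech.} 508 (2004).

\bibitem{Yu} V. I. Yudovich, Eleven great problems of mathematical hydrodynamics,
\emph{Mosc. Math. J.} 3 (2003), 711--737.

\end{thebibliography}

\end{document}
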